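\documentclass[12pt]{article}
\usepackage[fleqn]{amsmath}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Salem Numbers and Fundamental Groups of Surfaces in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that, for every prime \(p\), some smooth projective surface in characteristic \(p\) has a prime-to-\(p\) fundamental group that belongs to no smooth projective variety in characteristic zero. In one family of examples, built from Salem numbers of degree six, the pro-\(\ell\) fundamental groups are completions of a discrete group but of no K\"ahler group; in another, they are not completions of any finitely generated group.
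\end{abstract}

\section{Overview}

Nearly every known prime-to-\(p\) fundamental group in characteristic \(p\) is computed by comparison with a complex variety. Grothendieck (\cite{SGA1}, Exp.\ X) shows that the maximal prime-to-\(p\) quotient of the \'etale fundamental group is constant in smooth proper families, which determines it for curves and for all other varieties that lift to characteristic zero. Pridham \cite{Pri} and Arapura \cite{Ara} show that, even without a lift, this quotient obeys several of the restrictions known for K\"ahler groups (the fundamental groups of compact K\"ahler manifolds). So one is led to ask:
\begin{quote}
Is the prime-to-\(p\) fundamental group of a smooth projective variety in characteristic \(p\) always that of a smooth projective variety in characteristic zero?
\end{quote}
The closest earlier result is due to Esnault, Srinivas, and Stix \cite{ESS}, who construct varieties whose \emph{full} fundamental groups obstruct lifting. Their obstruction is the action of the Galois group of a cover whose degree is divisible by \(p\), so it is not an invariant of the prime-to-\(p\) quotient; as far as we know, the question has remained open. Here, we give a negative answer for every \(p\) and in the least possible dimension, using only the maximal pro-\(\ell\) quotient for any one prime \(\ell \neq p\).

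Suppose that \(f\) is a group automorphism of a two-dimensional complex torus \(T\) with entropy \(\log(\lambda)>0\). Then \(\lambda\) is a Salem number whose minimal polynomial \(S(t)\) divides the characteristic polynomial for \(f^*\) on \(H^2(T,\Z)\) and has degree two, four, or six. Reschke \cite{Res} shows that this degree governs projectivity: in degree two \(T\) is projective; in degree four it is either projective or made so by a change of complex structure called reorientation; and in degree six it is never projective. We transfer this trichotomy from automorphisms to groups. In \S 2.1, we attach to the pair \((H_1(T,\Z),f_*)\) an explicit finitely generated torsion-free two-step nilpotent group \(\Gamma_f\). We write \(\Delta^{(\ell)}\) for the pro-\(\ell\) completion of a discrete group \(\Delta\), and also for the maximal pro-\(\ell\) quotient of a profinite group \(\Delta\).

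\begin{theorem}
Let \(f\) and \(S(t)\) be as above, and let \(P(t)\) be the characteristic polynomial for \(f_*\) on \(H_1(T,\Z)\).
\begin{itemize}
\item[1)] If \(\deg(S(t))\) is \(2\) or \(4\), then \(\Gamma_f\) is the fundamental group of a smooth complex projective surface.
\item[2)] If \(\deg(S(t))=6\), then both of the following hold.
\begin{itemize}
\item[a)] There is no prime \(\ell\) for which \(\Gamma_f^{(\ell)}\) is the pro-\(\ell\) completion of a K\"ahler group.
\item[b)] If \(p\) is a prime modulo which \(P(t)\) is a product of distinct irreducible polynomials of even degree, then there is a smooth projective surface \(X\) over \(\overline{\F}_p\) with \(\pi_1(X)^{(\ell)} \cong \Gamma_f^{(\ell)}\) for every prime \(\ell \neq p\).
\end{itemize}
\end{itemize}
\end{theorem}
\noindent (See \S 4.3 below for the proof.)

For each \(f\) in (2), the primes in (b) have positive density, and every prime occurs in (b) for some \(f\). (See \S 4.4 below.) The \'etale fundamental group of a smooth projective variety over an algebraically closed field of characteristic zero is the profinite completion of a K\"ahler group; so (2) answers the question. Note that the pro-\(\ell\) groups in (b) all come from a single discrete group, which does not depend on \(p\) or \(\ell\). What fails in characteristic zero is only the existence of a polarization.

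The same construction also gives surfaces for which there is no discrete group at all.

\begin{theorem}
For every prime \(p\), there is a smooth projective surface \(X\) over \(\overline{\F}_p\) such that, for every prime \(\ell \neq p\), the group \(\pi_1(X)^{(\ell)}\) is not the pro-\(\ell\) completion of any finitely generated group.
\end{theorem}
\noindent (See \S 5.1 below for the proof.)

In particular, none of these pro-\(\ell\) groups arises from a complex variety of any kind, even one that is open or singular.
\\
\\
\noindent \textbf{Attributions.} Reorientation and the degree-six obstruction are Reschke's \cite{Res}. The device of recording an endomorphism by two factors, a diagonal, and a graph is taken from Voisin's solution of the Kodaira problem \cite{Voi}. Esnault, Oguiso, and Yu \cite{EOY} use Salem numbers of maximal degree to obstruct the lifting of automorphisms of K3 surfaces. The realization of nilpotent groups by linear sections of \(\C^*\)-bundles goes back to Sommese and Van de Ven \cite{SVV}, Campana \cite{Cam}, and Carlson and Toledo \cite{C_T}. The last step in the proof of Theorem 1.2 is Serre's observation that the endomorphisms of a supersingular elliptic curve cannot act on a two-dimensional rational vector space; an obstruction of this type is also used in \cite{ESS}.

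\section{Nilpotent Groups Attached to Endomorphisms}

Throughout this section, \(R\) is \(\Z\) or \(\Z_\ell\), \(H\) is a free \(R\)-module of rank \(2g>0\) with dual \(H^\vee\), and \(\varphi=(\varphi_1,\dots,\varphi_m)\) is a non-empty list of endomorphisms of \(H\). Set \(r=m+3\) and, for \(1 \leq i \leq r\),
\[a_i=(r+8)g+i, \qquad d_i=2(a_i-g).\]
(These integers only need to be large and distinct.) Define surjections \(\psi_i:H \oplus H \rightarrow H\) by
\[\psi_1(x,y)=x, \quad \psi_2(x,y)=y, \quad \psi_3(x,y)=x+y, \quad \psi_{3+j}(x,y)=x+\varphi_j(y).\]

\subsection{Construction of the Groups}

\begin{definition}
Let
\[\Lambda = H \oplus H \oplus \bigoplus_{i=1}^r (H^\vee \oplus R^{2d_i}),\]
and write its elements as \(v=(x,y,(\eta_i,u_i)_i)\). Let \(\beta=(\beta_1,\dots,\beta_r)\), where
\[\beta_i(v,v') = \eta_i'(\psi_i(x,y)) + \sum_{s=1}^{d_i} u_{i,s}\,u'_{i,d_i+s}.\]
The group \(\Gamma(H,\varphi)\) is the set \(R^r \times \Lambda\) with the product
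\[(z,v)(z',v')=(z+z'+\beta(v,v'),v+v').\]
For an automorphism \(f\) of a torus \(T\), we set \(\Gamma_f=\Gamma(H_1(T,\Z),f_*)\).
\end{definition}

So \(\Gamma(H,\varphi)\) is the central extension of \(\Lambda\) by \(R^r\) whose class is given by the alternating forms
\[\omega_i(v,v')=\beta_i(v,v')-\beta_i(v',v),\]
and these forms also give its commutators. It depends only on the isomorphism class of \((H,\varphi)\). Since pro-\(\ell\) completion is exact on finitely generated nilpotent groups, we have
\[\Gamma(H,\varphi)^{(\ell)} = \Gamma(H \otimes \Z_\ell,\varphi)\]
when \(R=\Z\).

Let \(s_i\) be the standard symplectic form on \(R^{2d_i}\), and give the module \(\Lambda_i = H \oplus H^\vee \oplus R^{2d_i}\), which has rank \(4a_i\), the unimodular alternating form
\[\sigma_i((x,\eta,u),(x',\eta',u')) = \eta'(x)-\eta(x')+s_i(u,u').\]
Then \(\omega_i\) is the pull-back of \(\sigma_i\) by the surjection
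\[\rho_i:\Lambda \rightarrow \Lambda_i, \qquad \rho_i(v)=(\psi_i(x,y),\eta_i,u_i).\]
The coordinates \(u_i\) appear in \(\omega_i\) and in no other \(\omega_j\). So the \(\omega_i\) are linearly independent modulo every prime of \(R\), and the commutator subgroup of \(\Gamma(H,\varphi)\) is all of \(R^r\).

\subsection{Recovery of the Endomorphisms}

For a finitely generated group \(\Delta\) with lower central series \(\Delta=\Delta_1 \supseteq \Delta_2 \supseteq \cdots\), set
\[V(\Delta)=\Hom(\Delta,\Q), \qquad N(\Delta)=\Hom(\Delta_2/\Delta_3,\Q) \subseteq \wedge^2 V(\Delta),\]
where the inclusion is dual to the commutator map. We use the same notation for a finitely generated pro-\(\ell\) group, with closed subgroups and continuous homomorphisms to \(\Q_\ell\). By the exactness noted above, the pair attached to \(\Delta^{(\ell)}\) is \((V(\Delta),N(\Delta)) \otimes \Q_\ell\). The \emph{support} of \(\nu \in \wedge^2 V\) is the smallest subspace \(V' \subseteq V\) with \(\nu \in \wedge^2 V'\); its dimension is the rank of \(\nu\). Fix an embedding of \(\Q_\ell\) in \(\C\).

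\begin{proposition}
Suppose that \(R=\Z_\ell\), and that \(\Delta\) is a finitely generated group with \(\Delta^{(\ell)} \cong \Gamma(H,\varphi)\). Then there are a subspace \(W \subseteq V(\Delta)\) and \(\Q\)-linear endomorphisms \(\Phi_1,\dots,\Phi_m\) of \(W\) such that:
\begin{itemize}
\item[1)] some isomorphism \(W \otimes \C \cong H^\vee \otimes \C\) takes each \(\Phi_j\) to the transpose of \(\varphi_j\);
\item[2)] \(W\) lies in the support of an element of \(N(\Delta)\); and
\item[3)] every linear automorphism of \(V(\Delta) \otimes \C\) that preserves \(N(\Delta) \otimes \C\) also preserves \(W \otimes \C\) and commutes there with each \(\Phi_j\).
\end{itemize}
\end{proposition}

\emph{Proof:} The hypothesis identifies \(V(\Delta) \otimes \C\) with \(\Lambda^\vee \otimes \C\), and \(N(\Delta) \otimes \C\) with the span of the \(\omega_i\). The rank of \(\omega_i\) is \(4a_i\). If \(\sum c_j \omega_j\) has two non-zero coefficients \(c_i\) and \(c_{i'}\), then it is non-degenerate on \(\C^{2d_i} \oplus \C^{2d_{i'}}\); so its rank is at least
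\[2d_i+2d_{i'} \geq 4(a_1+a_2-2g) > 4a_r.\]
Since the \(a_i\) are distinct, the elements of \(N(\Delta) \otimes \C\) with rank \(4a_i\) are exactly the non-zero multiples of \(\omega_i\). Thus the line \(\C\omega_i\) is preserved by the automorphisms in (3). It is also preserved by the semilinear action of every field automorphism of \(\C\), and hence is spanned by some \(\nu_i \in N(\Delta)\).

Let \(S_i \subseteq V(\Delta)\) be the support of \(\nu_i\), and set
\[W_i = S_i \cap \sum_{j \neq i} S_j.\]
These are rational subspaces whose complexifications are preserved by the automorphisms in (3). We compute them over \(\C\), omitting ``\(\otimes\,\C\)''. The space \(S_i=\rho_i^*(\Lambda_i^\vee)\) is the direct sum of \(\psi_i^*(H^\vee) \subseteq H^\vee \oplus H^\vee\) and the dual of the \(i\)th summand \(H^\vee \oplus R^{2d_i}\) of \(\Lambda\). Any two of \(\psi_1^*(H^\vee)\), \(\psi_2^*(H^\vee)\), and \(\psi_3^*(H^\vee)\) span \(H^\vee \oplus H^\vee\). So \(W_i=\psi_i^*(H^\vee)\); that is,
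\[W_1=\{(\xi,0)\}, \quad W_2=\{(0,\xi)\}, \quad W_3=\{(\xi,\xi)\}, \quad W_{3+j}=\{(\xi,\xi \circ \varphi_j)\}.\]
It follows that, over \(\Q\), each \(W_i\) with \(i \geq 3\) is the graph of a linear map \(t_i:W_1 \rightarrow W_2\), and that \(t_3\) is invertible. Take \(W=W_1\) and \(\Phi_j=t_3^{-1} \circ t_{3+j}\). \(\Box\)

\subsection{Recovery from K\"ahler Groups}

If \(\Delta\) is the fundamental group of a compact manifold \(M\), then \(V(\Delta)=H^1(M,\Q)\), and \(N(\Delta)\) is the kernel of the cup product \(\wedge^2 H^1(M,\Q) \rightarrow H^2(M,\Q)\). (See \cite{Sul}.) The following observation is in the spirit of \cite{Cam}; it has content only when \(M\) is not projective.

\begin{proposition}
Let \(M\) be a compact K\"ahler manifold. Then there is a polarizable Hodge substructure \(V_0 \subseteq H^1(M,\Q)\) such that \(N(\pi_1(M)) \subseteq \wedge^2 V_0\).
\end{proposition}

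\emph{Proof:} Let \(A\) be the Albanese torus of \(M\), and let \(I \subseteq A\) be the image of \(M\). By a theorem of Ueno (\cite{Uen}, Theorem 10.9), there is a subtorus \(A_0\) preserving \(I\) such that \(I/A_0\) is projective. Since \(I/A_0\) generates \(A_1=A/A_0\), the torus \(A_1\) is an abelian variety. Take \(V_0=H^1(A_1,\Q)\).

Let \(Z \rightarrow I/A_0\) be a projective resolution; then \(I'=Z \times_{A_1} A\) is a K\"ahler resolution of \(I\). Some K\"ahler modification \(M'\) of \(M\) maps onto \(I'\), and the rational cohomology of both \(M\) and \(I'\) injects into that of \(M'\). So the maps from \(H^*(A,\Q)\) to \(H^*(M,\Q)\) and to \(H^*(I',\Q)\) have the same kernel. In particular, \(H^1(A_1,\Q)\) injects into \(H^1(Z,\Q)\). As a real Lie group, \(A\) is \(A_1 \times A_0\); so \(I'\) is diffeomorphic to \(Z \times A_0\). The K\"unneth formula now shows that the kernel in degree two lies in \(H^2(A_1,\Q)=\wedge^2 V_0\). \(\Box\)

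\begin{proposition}
If the group \(\Delta\) in Proposition 2.2 is a K\"ahler group, then \(W\) carries a polarizable Hodge structure of type \(\{(1,0),(0,1)\}\) for which each \(\Phi_j\) is a Hodge endomorphism.
\end{proposition}

\emph{Proof:} Write \(\Delta=\pi_1(M)\) with \(M\) compact K\"ahler, and let \(z \in \C^*\) act by \(z\) on \(H^{1,0}(M)\) and by \(\overline{z}\) on \(H^{0,1}(M)\). The cup product is a morphism of Hodge structures, so this action preserves \(N(\Delta) \otimes \C\). By (3) in Proposition 2.2, \(W\) is a Hodge substructure and each \(\Phi_j\) is a Hodge endomorphism. By (2), \(W\) lies in the polarizable Hodge structure \(V_0\) from Proposition 2.3. \(\Box\)

\section{Surfaces Exhibiting the Nilpotent Groups}

Let \(A\) be an abelian variety of dimension \(g>0\) over an algebraically closed field \(k\), and let \(\varphi=(\varphi_1,\dots,\varphi_m)\) be a non-empty list of endomorphisms of \(A\). In this section, \(\ell\) always denotes a prime that is invertible in \(k\), and we fix identifications \(\Z_\ell(1) \cong \Z_\ell\). For an abelian variety \(B\), we write \(H_1(B)\) for the Tate module \(T_\ell B\) or, if \(k=\C\), also for \(H_1(B,\Z)\); first Chern classes are then alternating forms on \(H_1(B)\). We apply \S 2 with \(H=H_1(A)\).

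\begin{theorem}
There is a smooth connected projective surface \(X\) over \(k\) such that
\[\pi_1(X)^{(\ell)} \cong \Gamma(T_\ell A,\varphi)\]
for every \(\ell\). If \(k=\C\), then \(X\) can be chosen so that its topological fundamental group is \(\Gamma(H_1(A,\Z),\varphi)\).
\end{theorem}

We first realize these groups by a torus bundle that has a compactification with small boundary, and then cut the bundle by hyperplanes.

\subsection{Torus Bundles with Small Boundaries}

\begin{proposition}
There are an abelian variety \(B\) over \(k\) and line bundles \(M_1,\dots,M_r\) on \(B\) such that:
\begin{itemize}
\item[1)] for each choice of coefficients, some isomorphism \(H_1(B) \cong \Lambda\) takes each \(c_1(M_i)\) to \(\omega_i\); and
\item[2)] the \(\mathbb{G}_m^r\)-torsor \(Y \rightarrow B\) defined by the \(M_i\) is a dense open subset of a projective variety \(\overline{Y}\) in which \(\overline{Y} \setminus Y\) has codimension at least three.
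\end{itemize}
\end{proposition}

\emph{Proof:} Let \(E\) be an elliptic curve over \(k\), let \(A^\vee\) be the dual of \(A\), and set
\[D_i=(A \times A^\vee)^4 \times E^{a_i-8g}.\]
So \(\dim(D_i)=a_i\). By Zarhin's trick (\cite{Mil}, Remark 16.12), \(D_i\) carries an ample line bundle \(L_i\) that defines a principal polarization; so \(\theta_i=c_1(L_i)\) is unimodular. Let \(\pr:D_i \rightarrow A\) be the projection to the first factor, and set
\[Z_i=D_i \times D_i, \qquad M_i=L_i \boxtimes L_i^{-1}, \qquad q_i(b,b')=\pr(b)-\pr(b').\]
The homomorphism \(q_i:Z_i \rightarrow A\) has a section, so \(Z_i \cong A \times \ker(q_i)\).

The form \(c_1(M_i)=\theta_i \oplus (-\theta_i)\) is unimodular. The linear forms \(q_i^*\xi=(\pr^*\xi,-\pr^*\xi)\), for \(\xi \in H^\vee\), make up a direct summand of \(H_1(Z_i)^\vee\) that is isotropic for the dual form \(\theta_i^{-1} \oplus (-\theta_i^{-1})\). Over a principal ideal domain, a basis of an isotropic direct summand extends to a symplectic basis. Since \(H_1(Z_i)\) has rank \(4a_i\), we obtain an isomorphism \(H_1(Z_i) \cong \Lambda_i\) that takes \(c_1(M_i)\) to \(\sigma_i\) and takes \(q_i\) to the projection onto \(H\).

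The formulas for the \(\psi_i\) define homomorphisms \(A \times A \rightarrow A\). Set
\[B=\Big\{(z_1,\dots,z_r) \in \prod Z_i \ \Big|\ q_i(z_i)=\psi_i(q_1(z_1),q_2(z_2)) \text{ for } i \geq 3\Big\}.\]
Then \(B \cong A \times A \times \prod \ker(q_i)\) is an abelian subvariety of codimension \((r-2)g\). Its first homology is \(\Lambda\), and the projection to \(Z_i\) induces \(\rho_i\). So the pull-backs of the \(M_i\) to \(B\) satisfy (1).

Let \(R_i=\bigoplus_{n \geq 0} H^0(D_i,L_i^n)\). Since \(L_i\) is ample, the complement \(C_i\) of the vertex in \(\Spec(R_i)\) is the complement of the zero section in \(L_i^{-1}\). So the quotient
\[Y_i=(C_i \times C_i)/\mathbb{G}_m\]
by the diagonal action is the complement of the zero section in \(M_i\). It is an open subset of the projective variety \(J_i=\Proj(R_i \otimes R_i)\), where \(R_i \otimes R_i\) has the total grading. The complement \(J_i \setminus Y_i\) consists of two copies of \(D_i\), and \(\dim(J_i)=2a_i+1\); so this complement has codimension \(a_i+1\).

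The torsor \(Y\) is the preimage of \(B\) in \(\prod Y_i\), where it is closed of codimension \((r-2)g\). Let \(\overline{Y}\) be its closure in \(\prod J_i\). Then \(\overline{Y} \setminus Y\) lies in \(\prod J_i \setminus \prod Y_i\), so its codimension in \(\overline{Y}\) is at least
\[a_1+1-(r-2)g=10g+2. \quad \Box\]

\subsection{Linear Sections}

Embed \(\overline{Y}\) in a projective space, and set \(n=\dim(Y)\). Let \(U\) be the set of \((n-2)\)-tuples of hyperplanes whose intersection misses \(\overline{Y} \setminus Y\) and meets \(Y\) transversally. By Proposition 3.2 and Bertini's theorem, \(U\) is open and dense in the space of all tuples. The corresponding linear sections \(X_u \subseteq Y\) form a smooth projective family of surfaces over \(U\).

\begin{proposition}
For every \(u \in U(k)\) and every \(\ell\), the restriction map \(H^j(Y,\F_\ell) \rightarrow H^j(X_u,\F_\ell)\) is bijective for \(j \leq 1\) and injective for \(j=2\).
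\end{proposition}

\emph{Proof:} We recall Deligne's argument for general hyperplane sections. Let \(Y'\) be a smooth locally closed subvariety of projective space with pure dimension \(e\), let \(\iota:Y' \rightarrow \overline{Y'}\) be the inclusion in its closure, and set \(K=R\iota_*\F_\ell\). The universal hyperplane section of \(\overline{Y'}\) is smooth over \(\overline{Y'}\). So smooth base change and generic base change (\cite{SGA45}, Th.\ finitude, 1.9) show that
\[H^j(\overline{Y'} \cap \Pi,K)=H^j(Y' \cap \Pi,\F_\ell)\]
for a general hyperplane \(\Pi\). The group \(H^j_c(\overline{Y'} \setminus \Pi,K)\) is dual to
\[H^{2e-j}(\overline{Y'} \setminus \Pi,\iota_!\F_\ell),\]
which vanishes for \(j<e\) because \(\overline{Y'} \setminus \Pi\) is affine of dimension \(e\) (\cite{SGA4}, Exp.\ XIV). Thus \(H^j(Y',\F_\ell) \rightarrow H^j(Y' \cap \Pi,\F_\ell)\) is bijective for \(j<e-1\) and injective for \(j=e-1\).

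Applying this \(n-2\) times gives the conclusion for some \(u \in U(k)\), which may depend on \(\ell\). By smooth and proper base change, the restriction maps form a morphism from a constant sheaf to a locally constant sheaf on the connected variety \(U\). So the conclusion holds for all \(u\). \(\Box\)

\subsection{Proof of Theorem 3.1}

\noindent \emph{Proof of Theorem 3.1:} Take \(X=X_u\) for any \(u \in U(k)\); it is connected by Proposition 3.3. Fix \(\ell\), and write \(\pi=\pi_1(X)\), \(G=\Gamma(T_\ell A,\varphi)\), and \(\Lambda=T_\ell B\). The map \(X \rightarrow B\) induces a homomorphism \(\pi \rightarrow \Lambda\).

We first lift this homomorphism to \(G\). For each \(s \geq 1\), both \(H^*(\Lambda,\Z/\ell^s)\) and \(H^*(B,\Z/\ell^s)\) are the exterior algebra on \(\Hom(\Lambda,\Z/\ell^s)\), and the class of the central extension \(G/\ell^s\Z_\ell^r \rightarrow \Lambda\) corresponds to \((c_1(M_i))_i\). The \(M_i\) become trivial on \(Y\), and hence on \(X\). Since \(H^2(\pi,\Z/\ell^s)\) injects into \(H^2(X,\Z/\ell^s)\), the extension splits when pulled back to \(\pi\). So the set of lifts \(\pi \rightarrow G/\ell^s\Z_\ell^r\) is non-empty; it is finite because \(H^1(X,\Z/\ell^s)\) is finite. Passing to the inverse limit gives a homomorphism
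\[h:\pi^{(\ell)} \rightarrow G\]
over \(\Lambda\).

Next, we compute the cohomology of \(G\) in low degrees. Set \(\overline{V}=\Hom(\Lambda,\F_\ell)\), and let \(\overline{N} \subseteq \wedge^2\overline{V}\) be the span of the \(\omega_i\). The Hochschild--Serre spectral sequence for \(G \rightarrow \Lambda\) has
\[E_2^{a,b}=\wedge^a \overline{V} \otimes \wedge^b(\F_\ell^r),\]
and its differential is the derivation that takes the \(i\)th basis vector of \(\F_\ell^r\) to \(\pm\omega_i\). Since the \(\omega_i\) are linearly independent, \(E_3^{0,1}=E_3^{0,2}=0\). Suppose that \(\sum \omega_i \wedge \alpha_i=0\) for some \(\alpha_i \in \overline{V}\). The terms with degree at least two in the coordinates \(u_i\) give \(s_i \wedge \alpha_i=0\); since \(s_i\) has rank greater than two, \(\alpha_i=0\). So \(E_3^{1,1}=0\), and inflation from \(\Lambda\) gives
\[H^1(G,\F_\ell)=\overline{V}, \qquad H^2(G,\F_\ell)=\wedge^2\overline{V}/\overline{N}.\]

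The Leray spectral sequence for the torsor \(Y \rightarrow B\) has the same \(E_2\)-terms, and its differential on \(E_2^{0,1}\) is given by the classes \(c_1(M_i)=\omega_i\). So \(H^1(Y,\F_\ell)=\overline{V}\), and the kernel of \(\wedge^2\overline{V} \rightarrow H^2(Y,\F_\ell)\) is \(\overline{N}\). By Proposition 3.3, the same is true with \(X\) in place of \(Y\). It follows that \(h^*\) is bijective on \(H^1(\,\cdot\,,\F_\ell)\) and injective on \(H^2(\,\cdot\,,\F_\ell)\). The first property implies that the homomorphism \(h\) of pro-\(\ell\) groups is surjective. The five-term exact sequence then shows that \(H^1(\ker(h),\F_\ell)\) has no non-zero \(G\)-invariant elements; since \(G\) and \(\ker(h)\) are pro-\(\ell\) groups, \(\ker(h)\) is trivial.

Finally, suppose that \(k=\C\). Then \(Y\) is a principal \((\C^*)^r\)-bundle with Chern classes \(\omega_i\) over the aspherical manifold \(B\); so its topological fundamental group is \(\Gamma(H_1(A,\Z),\varphi)\). A general hyperplane section of a smooth quasi-projective complex variety with dimension at least three has the same fundamental group as the variety (\cite{G_M}, Part II, \S 1.2). So a general \(X_u\) has this fundamental group as well. \(\Box\)

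\section{Characteristics Exhibiting the Groups \(\Gamma_f\)}

We return to the automorphism \(f\) of the two-dimensional complex torus \(T\), and set \(H=H_1(T,\Z)\).

\subsection{Characteristic Zero}

Write \(T\) as a quotient of \(\C^2\), in coordinates for which \(f\) is given by
\[(z_1,z_2) \mapsto (\gamma_1z_1,\gamma_2z_2)\]
with \(|\gamma_1|^2=|\gamma_2|^{-2}=\lambda\). The \emph{reorientation} \(T'\) of \(T\) is the same real torus with holomorphic coordinates \((z_1,\overline{z_2})\). The map \(f\) is also holomorphic on \(T'\), and the pair \((H,f_*)\) is unchanged. We use the following result.

\begin{theorem}[\cite{Res}, Theorem 1.1 and Proposition 3.2]
If \(S(t)\) has degree two, then \(T\) is projective. If \(S(t)\) has degree four, then exactly one of \(T\) and \(T'\) is projective. If \(S(t)\) has degree six, then \(T\) is not projective.
\end{theorem}

\subsection{Positive Characteristic}

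Suppose that \(\deg(S(t))=6\), so that \(S(t)\) is the characteristic polynomial for \(f_*\) on \(\wedge^2H\). A proper non-zero invariant subspace of \(H \otimes \Q\) would give one in \(\wedge^2H \otimes \Q\); so \(P(t)\) is irreducible. Its roots \(\gamma_1\), \(\overline{\gamma_1}\), \(\gamma_2\), and \(\overline{\gamma_2}\) are therefore distinct, and \(F=\Q[t]/P(t)\) is a totally imaginary quartic field. Although \(f\) has no model on a complex abelian surface, it has one on a supersingular abelian surface.

\begin{proposition}
Let \(p\) be as in case 2b of Theorem 1.1. Then there are an abelian surface \(A\) over \(\overline{\F}_p\) and an endomorphism \(\varphi\) of \(A\) such that
\[(T_\ell A,\varphi) \cong (H \otimes \Z_\ell,f_*)\]
for every prime \(\ell \neq p\).
\end{proposition}

\emph{Proof:} Let \(E\) be a supersingular elliptic curve over \(\overline{\F}_p\); so \(\mathcal{Q}=\End(E) \otimes \Q\) is the quaternion algebra ramified at \(p\) and \(\infty\). Every place of \(F\) above \(p\) or \(\infty\) has even local degree. So \(F\) splits \(\mathcal{Q}\), and hence embeds in the central simple algebra \(M_2(\mathcal{Q})=\End(E^2) \otimes \Q\) of degree four. (See \cite{Rei}, \S 28 and \S 32.) Let \(\varphi_0\) be the image of \(t\), and choose \(c \geq 1\) so that \(c\varphi_0^j\) is an endomorphism for \(0 \leq j \leq 3\). The image \(A_0\) of
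\[(c,c\varphi_0,c\varphi_0^2,c\varphi_0^3):E^2 \rightarrow (E^2)^4\]
is an abelian surface that is preserved by the companion matrix of \(P(t)\). So \(A_0\) has an endomorphism \(\varphi\) with \(P(\varphi)=0\).

The characteristic polynomial for \(\varphi\) on \(T_\ell A_0\) has degree four and integer coefficients (\cite{Mum}, \S 19), so it is \(P(t)\). Thus both \(T_\ell A_0 \otimes \Q_\ell\) and \(H \otimes \Q_\ell\) are free of rank one over \(F \otimes \Q_\ell\). If \(\ell\) does not divide the discriminant of \(P(t)\), then \(\Z_\ell[t]/P(t)\) is a product of discrete valuation rings, and so \(T_\ell A_0 \cong H \otimes \Z_\ell\) as modules over this ring. For each of the finitely many other \(\ell \neq p\), choose a \(\varphi\)-invariant submodule of finite index in \(T_\ell A_0\) that is isomorphic to \(H \otimes \Z_\ell\). These submodules define an \'etale isogeny \(A \rightarrow A_0\), and \(\varphi\) lifts to \(A\). \(\Box\)

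\subsection{Proof of Theorem 1.1}

\noindent \emph{Proof of Theorem 1.1:} If \(\deg(S(t))\) is \(2\) or \(4\), then Theorem 4.1 shows that \(T\) or \(T'\) is an abelian surface. Applying Theorem 3.1 to this surface and \(f\) gives (1).

Suppose that \(\deg(S(t))=6\). Then (b) follows from Proposition 4.2 and Theorem 3.1. For (a), assume that \(\Delta\) is a K\"ahler group with
\[\Delta^{(\ell)} \cong \Gamma_f^{(\ell)} = \Gamma(H \otimes \Z_\ell,f_*).\]
Propositions 2.2 and 2.4 give a polarizable rational Hodge structure \(W\) with \(h^{1,0}=h^{0,1}=2\) and a Hodge endomorphism \(\Phi\) of \(W\) whose characteristic polynomial is \(P(t)\). We finish with the argument behind the last case of Theorem 4.1. The characteristic polynomial for \(\wedge^2\Phi\) is the irreducible polynomial \(S(t)\), so \(\wedge^2W\) has no proper non-zero invariant subspace. The space of Hodge classes in \(\wedge^2W\) is invariant. It is non-zero because \(W\) has a polarization, and it is proper because \(\wedge^2W^{1,0} \neq \{0\}\). This is a contradiction. \(\Box\)

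\subsection{Examples for Case 2 in Theorem 1.1}

For any \(f\) in case 2, complex conjugation acts on the roots of \(P(t)\) as a product of two disjoint transpositions. So the Chebotarev density theorem shows that the primes in (b) have positive density.

Now fix a prime \(p\), and let \(q\) be another prime. The kernel of the norm \(\F_{p^4}^* \rightarrow \F_p^*\) has more than \(p^2\) elements, so there is a monic irreducible quartic over \(\F_p\) with constant term \(1\). Over \(\F_q\), there is a monic quartic with constant term \(1\) that is the product of a linear polynomial and an irreducible cubic. Let
\[P(t)=t^4+at^3+bt^2+ct+1 \in \Z[t]\]
reduce to these two quartics, with \(4b>a^2+c^2\). Then \(P(t)\) has no real roots. Its Galois group contains a \(4\)-cycle and a \(3\)-cycle, and so is the full symmetric group. Choose roots \(\gamma_1\) and \(\gamma_2\) that are neither equal nor conjugate, with \(|\gamma_1| \geq |\gamma_2|\). They embed \(\Z[t]/P(t)\) as a lattice in \(\C^2\), and multiplication by \(t\) gives an automorphism \(f\) of the quotient torus.

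The six products of pairs of distinct roots of \(P(t)\) are permuted transitively by the Galois group. They cannot all equal \(1\), so \(\lambda=|\gamma_1|^2>1\). No other product has magnitude greater than one, so the six products are distinct and \(\lambda\) has degree six. Thus \(f\) is in case 2, and \(p\) is one of the primes in (b).

For instance, \(P(t)=t^4+t+1\) (which appears in \cite{Res}, \S 4.4) has no real roots and has the required reductions for \(p=2\) and \(q=3\). The corresponding non-K\"ahler group \(\Gamma_f\) has Hirsch length \(420\), and (b) applies to a set of primes with density \(3/8\).

\section{Limitations on Discrete Models}

\subsection{Proof of Theorem 1.2}

\noindent \emph{Proof of Theorem 1.2:} Let \(E\) be a supersingular elliptic curve over \(\overline{\F}_p\). Since \(\End(E) \otimes \Q\) is a definite quaternion algebra, there are endomorphisms \(\varphi_1\) and \(\varphi_2\) of \(E\) and positive integers \(b_1\) and \(b_2\) such that
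\[\varphi_1^2=-b_1, \qquad \varphi_2^2=-b_2, \qquad \varphi_1\varphi_2=-\varphi_2\varphi_1.\]
Let \(X\) be the surface given by Theorem 3.1 for \(A=E\) and \(\varphi=(\varphi_1,\varphi_2)\). Assume that \(\pi_1(X)^{(\ell)} \cong \Delta^{(\ell)}\) for some \(\ell \neq p\) and some finitely generated group \(\Delta\). Then Proposition 2.2 gives a two-dimensional rational vector space \(W\) with endomorphisms \(\Phi_1\) and \(\Phi_2\) that satisfy the same three relations. So \(W \otimes \mathbb{R}\) is a module over Hamilton's quaternions with real dimension two, which is impossible. \(\Box\)

\begin{remark}
The proof of Proposition 2.2 uses only the pair \((V(\Delta),N(\Delta))\). Proposition 3.3 extends to \(\Z/\ell^s\)-coefficients by d\'evissage, so the kernel of the cup product on \(\wedge^2H^1(X,\Q_\ell)\) is the span of the \(\omega_i\). Thus, for the surface \(X\) in Theorem 1.2, the algebra \(H^*(X,\Q_\ell)\) is not obtained from any graded-commutative \(\Q\)-algebra by extension of scalars. We recall that a preprint by R.\ Hu and S.\ Zhang gives a smooth projective variety whose cohomology algebra has this property; we quote this from memory, and do not use it.
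\end{remark}

\begin{remark}
In positive characteristic, we have determined the pro-\(\ell\) quotients of \(\pi_1(X)\) for \(\ell \neq p\), but not the whole prime-to-\(p\) quotient. This suffices for the question in \S 1, since each of the former is the maximal pro-\(\ell\) quotient of the latter. It also shows, by Grothendieck's specialization theorem, that no smooth proper variety in characteristic \(p\) that shares one of these pro-\(\ell\) groups with a surface in Theorem 1.2 or in case 2b of Theorem 1.1 has a smooth projective lift to characteristic zero.
\end{remark}

\end{document}
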